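\documentclass[reqno, 11pt, a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\ba}{\mathbf{a}}
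\newcommand{\pa}{\parallel}
\newcommand{\om}{\omega}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cum}{cum}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Infinite thermal conductivity for quantum chains]{Infinite thermal conductivity for quantum molecular chains with Euclidean invariant interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider quantum anharmonic chains with an arbitrary unit cell, whose atoms move in $\R^n$, $n\geq 2$, and interact through a smooth confining potential invariant under Euclidean motions. We show that the Kubo thermal conductivity is infinite at every positive temperature and every tension. At Laplace parameter $\lambda$ it is at least of order $\lambda^{-1/3}$ under tension, and at least of order $\sqrt{\log(1/\lambda)}$ without tension. The evolution is unitary, and no smallness or ergodic hypothesis is made. The proof uses the balance of angular momentum to construct almost conserved operators.
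\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Model}

Fix $n\geq 2$ and $\nu\geq 1$. We consider a chain of cells $x=0,\ldots,N$, each made of $\nu$ distinguishable atoms in $\R^n$. The masses may vary within a cell. Units are chosen so that $\hbar$, Boltzmann's constant and the mass of a cell are equal to one. Cell $x$ is described by its centre of mass $q_x\in\R^n$ and by mass-weighted relative (Jacobi) coordinates $\xi_x\in(\R^n)^{\nu-1}$, with momenta $p_x=-i\nabla_{q_x}$ and $\pi_x=-i\nabla_{\xi_x}$. Consecutive cells interact through
\[
U_x:=U(\xi_x,r_x,\xi_{x+1}),\qquad r_x:=q_{x+1}-q_x .
\]
Any periodic interaction of finite range can be written in this way by enlarging the cell. For $\nu=1$ the variables $\xi_x,\pi_x$ are absent.

\begin{assumption}[Confinement and Euclidean invariance]\label{asm:U}
The function $U$ is smooth, each of its derivatives is polynomially bounded, and $U(y)/|y|\to\infty$ as $|y|\to\infty$. Moreover, $U(O\xi,Or,O\xi')=U(\xi,r,\xi')$ for every orthogonal $n\times n$ matrix $O$, acting on all vectors simultaneously.
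\end{assumption}

We write $v^\pa$ and $v^\perp$ for the first and the second coordinate of $v\in\R^n$. Cell $0$ is clamped, with $q_0=0$ and $\xi_0$ fixed, and cell $N$ is pulled by a force $fe_1$, where $f\in\R$ is the \emph{tension}. The Hamiltonian on $L^2(\R^{n\nu N})$ is
\begin{equation}\label{eq:H}
H:=\sum_{x=0}^N H_x,\qquad H_x:=\tfrac12\big(|p_x|^2+|\pi_x|^2\big)+U_x-f r_x^\pa ,
\end{equation}
where the kinetic term is omitted for $x=0$ and the potential terms are omitted for $x=N$. For $\beta\in(0,\infty)$ the Gibbs state is $\av{A}_N:=\Tr(Ae^{-\beta H})/\Tr e^{-\beta H}$, and $A(t):=e^{itH}Ae^{-itH}$.

Let $\tau_x:=\nabla_rU(\xi_x,r_x,\xi_{x+1})$ be the force transmitted between the cells $x$ and $x+1$. We have $i[H,H_x]=j_{x-1}-j_x$ with $j_{-1}=j_N=0$ and
\[
j_x:=i[H_x,H_{x+1}]=-(\tau_x-fe_1)\circ p_{x+1}-\nabla_{\xi_{x+1}}U_x\circ\pi_{x+1},
\]
where $\circ$ is the symmetrised scalar product. This is the energy current with the convective part removed. The total \emph{heat current} is
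\begin{equation}\label{eq:J}
J:=\sum_{x=0}^{N-1}j_x=i[H,\cX],\qquad \cX:=\sum_{x=0}^N xH_x .
\end{equation}
Linear response theory \cite{Lu64} expresses the thermal conductivity through the Duhamel inner product
\[
(A,B)_N:=\frac1{\Tr e^{-\beta H}}\int_0^1\Tr\big(e^{-s\beta H}A^*e^{-(1-s)\beta H}B\big)\,ds .
\]
Namely, for $\lambda>0$ we set
\begin{equation}\label{eq:kappa}
\kappa_N(\lambda):=\frac{\beta^2}{N}\int_0^\infty e^{-\lambda t}\,\big(J(t),J\big)_N\,dt,\qquad
\kappa(\lambda):=\liminf_{N\to\infty}\kappa_N(\lambda).
\end{equation}
The \emph{Kubo conductivity} is the limit of $\kappa(\lambda)$ as $\lambda\downarrow0$. Fourier's law requires it to be finite.

\subsection{Main Results}

It is a long-standing conjecture that Fourier's law fails in one-dimensional solids that conserve momentum; we refer to \cite{BLR00,LLP03,LLP26} for surveys. For classical chains, hydrodynamic arguments predict $\kappa(\lambda)\approx\lambda^{-1/3}$ in the generic scalar case \cite{NR02,Sp14}, and chains with transverse motion have been studied by simulation and mode coupling theory in \cite{WL04,BCM19}. For realistic molecules the question is disputed. Divergence has been reported for polyethylene \cite{HC08}, and phonon Boltzmann calculations predict it for nanotubes under strain \cite{BNPR21}. On the other hand, it is argued in \cite{BCDFD21} that transverse modes make the conductivity of an unstrained nanotube finite.

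The rigorous theory is much more limited. Transport is ballistic in harmonic chains \cite{RLL67} and in integrable quantum systems whose energy current overlaps with a conserved charge \cite{ZNP97}. Divergence is also known for harmonic and exponential interactions perturbed by a conservative noise \cite{BBO09,BG14}. The general statement in \cite{PC00} concerns a current which still contains its convective part, see \cite{NR02}. The works closest to ours are those of Prosen \cite{Pr14} and Doyon \cite{Do22}, which bound transport coefficients from below by means of quadratic expressions in conserved densities (see also \cite{MDY20}). Under light-cone estimates these bounds are positive but finite. In \cite{Do22} divergence is derived from further hypotheses on space-time correlations, which remain unproved. We know of no earlier proof of infinite conductivity for a non-integrable quantum Hamiltonian.

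Our main result proves the conjecture, in the form \eqref{eq:kappa}, for all the quantum chains introduced above. In what follows $c$ stands for a positive constant whose value may differ from line to line, whereas numbered constants are fixed. Constants may depend on $n,\nu,U,\xi_0,\beta$ and $f$, but never on $N$, on $\lambda$, or on the length scales $\ell$ and $M$ used below.

\begin{theorem}\label{thm:main}
Let $n\geq2$, $\beta\in(0,\infty)$ and $f\in\R$, and suppose that Assumption~\ref{asm:U} holds. Then there exist $c_1,\lambda_0\in(0,1)$ such that the following hold for all $\lambda\in(0,\lambda_0]$.
\begin{enumerate}
\item[(i)] If $f\neq0$, then $\kappa(\lambda)\geq c_1\lambda^{-1/3}$.
\item[(ii)] If $f=0$, then $\kappa(\lambda)\geq c_1\sqrt{\log(1/\lambda)}$.
\end{enumerate}
In particular, the Kubo conductivity is infinite.
\end{theorem}

\begin{remark}
(i) The divergence is not caused by convection. Indeed, $(J,p_x)_N=0$ for every $x$, by \eqref{eq:kubo} and \eqref{eq:means} below.

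(ii) We do not claim that the rates are optimal. The scalar chain $n=1$ is not covered, and neither is the steady state between two reservoirs.

(iii) The constants are not explicit. At $f=0$ the Gibbs state has a finite orientational correlation length, and our test operators live on larger scales. The theorem is therefore compatible with a long plateau of $\kappa$ for a stiff molecule.
\end{remark}

Theorem~\ref{thm:main} has a counterpart in the time domain. Let $Q(t):=\int_0^tJ(s)\,ds$ be the total heat displacement up to time $t$. For diffusive transport its variance per cell would grow linearly in $t$.

\begin{theorem}\label{thm:heat}
In the setting of Theorem~\ref{thm:main} there exists $c_2>0$ such that, for all $t\geq1/\lambda_0$,
\[
\liminf_{N\to\infty}\ \frac1N\max_{0\leq s\leq t}\av{Q(s)^2}_N\ \geq\
\begin{cases}
c_2\,t^{4/3} & \text{if } f\neq0,\\
c_2\,t\sqrt{\log t} & \text{if } f=0.
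\end{cases}
\]
\end{theorem}

\begin{example}[Polymers and nanotubes]
The simplest case is the quantum Fermi--Pasta--Ulam--Tsingou chain with vector displacements, where $\nu=1$ and $U(r)=\alpha_1|r|^2+\alpha_2|r|^4$ with $\alpha_1\in\R$ and $\alpha_2>0$. More generally, take a periodic graph of chemical bonds such that each cell is connected and consecutive cells are joined. Give each bond a superlinear potential, and add any terms of finite range that are bounded below, such as bending, torsion and non-bonded terms. Suppose that all terms are smooth functions of squared interatomic distances with polynomially bounded derivatives. Then Assumption~\ref{asm:U} holds once the internal energy of each cell is shared equally between $U_{x-1}$ and $U_x$. This covers smooth force fields with unbreakable bonds for polymers, ribbons, nanowires and nanotubes.
\end{example}

\subsection{The Method}

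By the Cauchy--Schwarz inequality, an extensive operator $F$ whose overlap with $J$ is of order one per cell gives
\[
\kappa(\lambda)\geq\frac{c}{\lambda\norm{F}^2+\lambda^{-1}\norm{LF}^2},
\]
where $L=i[H,\cdot\,]$ and $\norm{\cdot}^2$ is the variance per cell. The right hand side involves only static correlations. Resolvent bounds of this kind are standard for stochastic dynamics \cite{LQSY04,BG14}. Following \cite{Pr14,Do22}, we start from the product of stretch and momentum, cut off at distance $\ell$. It satisfies $\norm{F}^2\approx\ell$ and $\norm{LF}^2\approx\ell^{-1}$, and so it only yields $\kappa(\lambda)\geq c$. To do better one has to show that the momentum current is close to a conserved density, up to a time derivative. This is usually where an ergodic hypothesis is needed.

For the transverse current we use rotation invariance instead. The torque $r_x\wedge\tau_x$ is the sum of a time derivative and a lattice gradient. Under tension the mean of $r_x^\pa$ is non-zero, so this identity contains a term linear in $\tau_x^\perp$, and we can solve for it. Without tension there is no such term. We then multiply the identity by the fluctuating stretch, and the variance of the stretch takes over the role of its mean. The error is the Dirichlet energy of a cut-off function on $\Z^2$, which is small for the logarithmic cut-off familiar from \cite{MS77}.

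Both constructions produce polynomials in non-commuting unbounded operators, spread over many cells. In Section~\ref{sec:corr} we estimate their variances at arbitrary temperature, by representing them as local functionals of a Markov chain of Brownian loops. Section~\ref{sec:lower} contains the construction of the test operators and the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:heat} is deduced in Section~\ref{sec:heat}.

\section{Correlation estimates in the Gibbs state}\label{sec:corr}

Let $\cA$ be the $*$-algebra generated by the components of $p_x$ and $\pi_x$, $x\in\Z$, and by those smooth functions of finitely many $r_x,\xi_x$ whose derivatives of all orders are polynomially bounded. For $A\in\cA$ we denote by $A_x$ its translate by $x$ cells. With $H_x$ given by the full expression in \eqref{eq:H}, the finite sum $LA:=i\sum_{x\in\Z}[H_x,A]$ defines a derivation of $\cA$ which commutes with translations and adjoints. It agrees with $i[H,A]$ for operators located away from the ends of the chain.

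The following proposition contains all that we need to know about the Gibbs state. Given $X^1,\ldots,X^k\in\cA$ and $x_1,\ldots,x_k\in\Z$, we write $X_I:=\prod_{i\in I}X^i_{x_i}$ for $I\subset[k]:=\{1,\ldots,k\}$, with the factors in increasing order of $i$.

\begin{proposition}\label{prop:cluster}
Suppose that Assumption~\ref{asm:U} holds.
\begin{enumerate}
\item[(i)] For $A\in\cA$, $\av{A_x}_N$ converges to a limit $\av{A}$ as $\min(x,N-x)\to\infty$. The state $\av{\cdot}$ is invariant under translations and under all orthogonal maps fixing $fe_1$. It satisfies $\av{LA}=0$, and $\av{A}$ is real if $A$ is a differential operator with real coefficients.
\item[(ii)] For any $X^1,\ldots,X^k\in\cA$ there exist $c,\gamma>0$ such that, for all $x_1,\ldots,x_k$ and all $I\subset[k]$ with $x_j-x_i\geq d\geq0$ whenever $i\in I$ and $j\notin I$,
\begin{equation}\label{eq:cluster}
|\av{X_I}|\leq c,\qquad \big|\av{X_{[k]}}-\av{X_I}\av{X_{[k]\setminus I}}\big|\leq c\,e^{-\gamma d}.
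\end{equation}
The same bounds hold for $\av{\cdot}_N$, uniformly in $N$, for operators acting on the finite chain.
\end{enumerate}
\end{proposition}

The proof combines the classical functional integral representation of reduced density matrices \cite{Gi71} with Jentzsch's theorem, which we recall first.

\begin{lemma}\label{lem:jentzsch}
Let $\mu$ be a $\sigma$-finite measure and let $\cT$ be a compact integral operator on $L^2(\mu)$ whose kernel is positive almost everywhere. Then the spectral radius of $\cT$ is a positive, algebraically simple eigenvalue. The associated eigenfunctions of $\cT$ and $\cT^*$ can be chosen positive almost everywhere, and the rest of the spectrum lies in a strictly smaller disc.
\end{lemma}

\begin{proof}
See \cite[Theorems~V.5.2 and V.6.6]{Sch74}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cluster}]
We proceed in three steps.

\medskip
\emph{Step 1.} We first represent expectations by loops. Let $\bq\in\R^D$, $D=n\nu N$, collect all coordinates, and write $H=-\frac12\Delta+V$. By the Feynman--Kac formula, the kernel of $e^{-\beta H}$ is
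\begin{equation}\label{eq:FK}
\Gamma(\bq+\ba,\bq)=\frac{e^{-|\ba|^2/2\beta}}{(2\pi\beta)^{D/2}}\,
\mathrm E\Big[\exp\Big(-\int_0^\beta V\big(\bq+\mathbf B(t)+(1-t/\beta)\ba\big)\,dt\Big)\Big],
\end{equation}
where $\mathbf B$ is a Brownian bridge from $0$ to $0$ of duration $\beta$. The potential $V$ grows at least linearly, its derivatives are polynomially bounded, and $\sup|\mathbf B|$ has Gaussian tails. Differentiating \eqref{eq:FK} therefore shows that $\Gamma$ is a Schwartz function, for every $\beta>0$. Hence $H$ has a basis of Schwartz eigenfunctions. Call a differential operator \emph{admissible} if its coefficients are smooth with polynomially bounded derivatives. For such $A$, the operator $Ae^{-\beta H}$ has a Schwartz kernel. It is thus of trace class, and computing in the eigenbasis gives $\av{[H,A]}_N=0$.

Let $\mathbb P_N$ be the probability measure on loops $\bq(t)=\bq+\mathbf B(t)$ with density proportional to $\exp(-\int_0^\beta V(\bq(t))\,dt)$ with respect to $d\bq\otimes\mathrm{Law}(\mathbf B)$. For $A=G(\bq)\partial^\alpha$, \eqref{eq:FK} gives
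\begin{equation}\label{eq:symbol}
\av{A}_N=\mathbb E_N[\hat A],\qquad \hat A:=G(\bq)\,\partial_{\ba}^\alpha e^{-\Phi(\ba)}\big|_{\ba=0},
\end{equation}
where
\[
\Phi(\ba):=\frac{|\ba|^2}{2\beta}+\int_0^\beta\Big(V\big(\bq(t)+(1-t/\beta)\ba\big)-V(\bq(t))\Big)\,dt .
\]
We extend $A\mapsto\hat A$ by linearity. Each term of $V$ involves only two consecutive cells. Hence $\hat A$ depends only on the cells on which $A$ acts and on their neighbours. Furthermore, $\Phi(\ba+\ba')=\Phi(\ba)+\Phi(\ba')$ if $\ba$ and $\ba'$ are supported on sets of cells at distance at least two. It follows that
\begin{equation}\label{eq:mult}
\widehat{AB}=\hat A\hat B
\end{equation}
whenever $A$ and $B$ act on two such sets.

\medskip
\emph{Step 2.} Next we introduce the transfer operator. Let $B_x$ and $B'_x$ be the components of $\mathbf B$ belonging to $q_x$ and $\xi_x$. Set $\om_x:=(B_x,\xi_x,B_x')$ and $\zeta_x:=q_{x+1}-q_x$, so that
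\[
\xi_x(t)=\xi_x+B'_x(t),\qquad r_x(t)=\zeta_x+B_{x+1}(t)-B_x(t).
\]
Let $\mu$ be the product of the two bridge laws and of Lebesgue measure in $\xi$. In these variables $\mathbb P_N$ has density proportional to $\prod_{x=0}^{N-1}e^{-I(\om_x,\zeta_x,\om_{x+1})}$ with respect to $\prod_{x=0}^{N-1}d\zeta_x\,\mu(d\om_{x+1})$. Here $\om_0=(0,\xi_0,0)$ and
\[
I(\om_x,\zeta_x,\om_{x+1}):=\int_0^\beta\Big(U\big(\xi_x(t),r_x(t),\xi_{x+1}(t)\big)-fr_x^\pa(t)\Big)\,dt .
\]
Put $s(\om):=\sup|B|+\sup|B'|$ and $\varpi(\om,\zeta,\tilde\om):=1+|\xi|+|\zeta|+|\tilde\xi|+s(\om)+s(\tilde\om)$. By Assumption~\ref{asm:U},
\[
I(\om,\zeta,\tilde\om)\geq\beta\big(|\xi|+|\zeta|+|\tilde\xi|-s(\om)-s(\tilde\om)\big)-c .
\]
Consequently, for every $m\geq0$,
\begin{equation}\label{eq:Tm}
\cT_m(\om,\tilde\om):=\int\varpi^me^{-I}\,d\zeta\leq c(m)\,\rho(\om)\rho(\tilde\om),\qquad
\rho(\om):=e^{2\beta s(\om)-\beta|\xi|/2},
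\end{equation}
and $\rho\in L^1(\mu)\cap L^2(\mu)$. Thus the $\cT_m$ are Hilbert--Schmidt, and Lemma~\ref{lem:jentzsch} applies to $\cT:=\cT_0$. After adding a constant to $U$ we may assume that its spectral radius is one. Then, in operator norm,
\begin{equation}\label{eq:gap}
\cT^d=\varphi\otimes\varphi^*+O(e^{-\gamma d})
\end{equation}
for some $\gamma>0$, where $\varphi,\varphi^*$ are positive and $(\varphi^*|\varphi)=1$ in the scalar product of $L^2(\mu)$. The normalising constant of $\mathbb P_N$ is $z_N=(u|\cT^{N-2}v)$, where $u:=\cT(\om_0,\cdot)$ and $v:=\cT1$ are positive and bounded by $c\rho$. In particular $z_N\to(u|\varphi)(\varphi^*|v)>0$.

\medskip
\emph{Step 3.} Consider a product $A=X_I$, and group its factors into clusters at mutual distance at least two. Up to translation there are finitely many possible clusters, so \eqref{eq:symbol} and \eqref{eq:mult} give
\begin{equation}\label{eq:polybound}
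|\hat A|\leq c\prod_{x\in\Delta}\varpi(\om_x,\zeta_x,\om_{x+1})^m ,
\end{equation}
where $c$, $m$ and $|\Delta|$ are bounded independently of the positions of the factors. Suppose that $\hat A$ depends only on the bonds $x\in[a,b]\subset[1,N-2]$. Let $\cT_A(\om_a,\om_{b+1})$ be the integral of $\hat A\prod_{x=a}^be^{-I(\om_x,\zeta_x,\om_{x+1})}$ over all other variables of these bonds. By \eqref{eq:polybound}, this kernel is dominated by a composition of a bounded number of operators $\cT_m$ and powers of $\cT$. Hence the norm of $\cT_A$ is at most $c$. Since
\begin{equation}\label{eq:transfer}
\av{A}_N=z_N^{-1}\big(u\,\big|\,\cT^{a-1}\cT_A\cT^{N-2-b}v\big),
\end{equation}
we obtain the first bound in \eqref{eq:cluster}. If $\hat A$ involves the first or the last bond, we absorb that bond into $u$ or $v$, which remain bounded by $c\rho$ thanks to \eqref{eq:Tm}.

For the second bound we may assume that $d$ is large. Then $X_{[k]}=AB$ with $A=X_I$ and $B=X_{[k]\setminus I}$, and by \eqref{eq:mult} the formula \eqref{eq:transfer} for $AB$ contains $\cT_A\cT^{d'}\cT_B$ with $d'\geq d-c$. Inserting \eqref{eq:gap} for the middle factor, we get
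\[
z_N\av{AB}_N=\Lambda(A)\Lambda'(B)+O(e^{-\gamma d}),
\]
where $\Lambda(A)$ and $\Lambda'(B)$ are the two resulting bounded scalar products. The same formula holds with $A$, $B$ or both replaced by $1$, and these four formulas imply \eqref{eq:cluster}.

Finally, \eqref{eq:gap} and \eqref{eq:transfer} show that $\av{A_x}_N\to(\varphi^*|\cT_A\varphi)=:\av{A}$ for every $A\in\cA$. The bounds \eqref{eq:cluster} and the identity $\av{LA}=0$ pass to the limit. An orthogonal map fixing $fe_1$ preserves $\mu$ and $I$. By uniqueness it fixes $\varphi$ and $\varphi^*$, and so it preserves $\av{\cdot}$. The reality statement is clear from \eqref{eq:symbol}.
\end{proof}

We can now define the variance per cell. For $A,B\in\cA$ let
\[
\ip{A}{B}:=\sum_{x\in\Z}\big(\av{A_x^*B}-\av{A^*}\av{B}\big),\qquad
\norm{A}^2:=\tfrac12\big(\ip{A}{A}+\ip{A^*}{A^*}\big),
\]
and let $A^{[N]}$ be the sum of $A_x$ over $\sqrt N\leq x\leq N-\sqrt N$. By Proposition~\ref{prop:cluster} and dominated convergence,
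\begin{equation}\label{eq:limit}
\ip{A}{B}=\lim_{N\to\infty}\frac1N\Big(\av{(A^{[N]})^*B^{[N]}}_N-\av{(A^{[N]})^*}_N\av{B^{[N]}}_N\Big).
\end{equation}
Thus $\ip{\cdot}{\cdot}$ is positive semi-definite, $\norm{\cdot}$ is a seminorm, and $|\ip AB|\leq2\norm A\norm B$. Applying $\av{L\,\cdot\,}=0$ to $A_x^*B$ gives $\ip{LA}{B}=-\ip{A}{LB}$. We write $A\simeq B$ if $A-B$ is a linear combination of constants and of differences $C_x-C$ with $C\in\cA$. In that case $\norm{A-B}=0$.

For vectors set $v\wedge w:=v^\pa w^\perp-v^\perp w^\pa$, and for tuples of vectors sum this expression over the entries. The internal angular momentum of a cell and the torque transmitted to the next cell are
\[
S_x:=\xi_x\wedge\pi_x,\qquad m_x:=\xi_{x+1}\wedge\nabla_{\xi_{x+1}}U_x .
\]
Since $p_x=i[H,q_x]$ and $\tau_x-fe_1=-i[H,\sum_{y>x}p_y]$, we have
\begin{equation}\label{eq:means}
\av{p_x}_N=0,\qquad \av{\tau_x}_N=fe_1 .
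\end{equation}
The operators $r^\perp_x$, $S_x$ and $m_x$ are odd under reflection of the second axis, so they have mean zero in the state $\av{\cdot}$. Let $\bar r:=\av{r_0^\pa}$, $\tilde r_x:=r_x-\bar re_1$ and $\tilde\tau_x:=\tau_x-fe_1$.

\begin{definition}
The set $\cB$ of \emph{basic observables} consists of $S_0$, $m_0$ and the first two coordinates of $\tilde r_0$, $p_0$ and $\tilde\tau_0$. For $M\geq2$, an operator is \emph{$M$-local} if it is a linear combination of products of at most three operators $X_x$ with $X\in\cB$ and $|x|\leq2M$, and the absolute values of the coefficients sum to at most $cM^2$.
\end{definition}

All basic observables are centred and symmetric. Define ordered cumulants by the usual relations $\av{X_I}=\sum_{\mathcal P}\prod_{P\in\mathcal P}\cum(X_P)$, where $\mathcal P$ runs over the partitions of $I$. A cumulant is a polynomial in the moments $\av{X_I}$, and it vanishes if all these moments factorise along a fixed non-trivial splitting of the indices. Splitting at the largest gap between the positions, we deduce from \eqref{eq:cluster} that, with a smaller $\gamma$,
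\begin{equation}\label{eq:cum}
\big|\cum(X^1_{x_1},\ldots,X^k_{x_k})\big|\leq c\,e^{-\gamma\diam\{x_1,\ldots,x_k\}},\qquad X^i\in\cB,\quad k\leq6 .
\end{equation}
The next two lemmas are the estimates used in Section~\ref{sec:lower}. We denote the $\ell^p$ norm of a kernel by $|\cdot|_p$.

\begin{lemma}\label{lem:wick}
Let $X,Y,Z\in\cB$, and let $a,b:\Z\to\R$ and $K:\Z^2\to\R$ be finitely supported.
\begin{enumerate}
\item[(i)] We have $\norm{\sum_xa(x)X_xZ}\leq c\,|a|_2$.
\item[(ii)] We have
\[
\Big\lVert\sum_{x,z}K(x,z)\Big(X_xY_zZ-\av{Y_zZ}X-\av{X_xZ}Y-\av{X_xY_z}Z\Big)\Big\rVert\leq c\,|K|_2 .
\]
\item[(iii)] If $\sum_xa(x)=0$, then
\[
\Big\lVert\sum_{x,z}a(x)b(z)X_xY_zZ\Big\rVert\leq c\,\big(|a|_2|b|_2+|a|_\infty|b|_1\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We start with (ii). Introduce the Wick polynomial
\[
W_{x,z,y}:=X_xY_zZ_y-\av{Y_zZ_y}X_x-\av{X_xZ_y}Y_z-\av{X_xY_z}Z_y-\av{X_xY_zZ_y}.
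\]
The operator in (ii) is equivalent under $\simeq$ to $T:=\sum K(x,z)W_{x,z,0}$. Expand $\av{W_{x',z',y'}^*W_{x,z,y}}$ in cumulants of the six factors. By inclusion--exclusion, the subtracted terms cancel exactly those partitions which have a block inside one of the two triples. This is the diagram formula for Wick polynomials (see e.g.\ \cite{LM16}); it only uses the moment--cumulant relations, so it applies to ordered products. Every remaining block meets both triples. By \eqref{eq:cum}, if one triple of positions is fixed, the sum of $|\av{W_{x',z',y'}^*W_{x,z,y}}|$ over the other triple is at most $c$. Hence the matrix
\[
\big((x',z'),(x,z)\big)\longmapsto\sum_{y}\big|\av{W^*_{y+x',y+z',y}W_{x,z,0}}\big|
\]
has bounded row and column sums, and Schur's test yields $\ip TT\leq c|K|_2^2$. The same argument applies to $T^*$, which proves (ii). Statement (i) follows in the same way with $X_xZ_y-\av{X_xZ_y}$ in place of $W$.

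For (iii), take $K(x,z)=a(x)b(z)$ in (ii). The coefficient of $X$ vanishes since $\sum a=0$. By \eqref{eq:cum}, those of $Y$ and $Z$ are at most $c|a|_\infty|b|_1$.
\end{proof}

\begin{lemma}\label{lem:slow}
Let $X\in\cB$ and let $R$ be $M$-local with $\av R=0$. Let $\ell\geq1$ and $\alpha>0$. Suppose that $a:\Z\to\R$ is supported in $[-3\ell,3\ell]$ and satisfies $|a|\leq\alpha$ and $|a(x)-a(x-1)|\leq\alpha/\ell$ for all $x$. Then $\norm R^2\leq cM^8$ and
\[
\Big\lVert\sum_xa(x)X_xR\Big\rVert^2\leq c\,\alpha^2\big(\ell\,\norm{R}^2+M^8\big).
\]
\end{lemma}

\begin{proof}
The argument for \eqref{eq:cum} also applies when an entry of the cumulant is one of the products making up $R$ or $R^*$, except that the gap is reduced by at most $4M$. The correlations and cumulants below are therefore at most $c$ times $M^2$ for each entry $R$ or $R^*$, and they decay exponentially once the diameter exceeds $cM$. This gives the first claim. With $T:=\sum_xa(x)X_xR$,
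\begin{align*}
\ip TT=\sum_{y,x,x'}a(x)a(x')\Big(&\av{X_{y+x'}X_x}\av{R_y^*R}+\av{R_y^*X_x}\av{X_{y+x'}R}\\
&+\cum(R_y^*,X_{y+x'},X_x,R)\Big).
\end{align*}
The last term contributes at most $c\alpha^2M^7$. In the first term we replace $a(x')$ by $a(x)$, and in the second we replace $a(x)a(x')$ by $a(y)a(-y)$. To bound the errors, note that for all $d,d'\in\Z$,
\[
\sum_y\big|a(y+d)a(\pm y+d')-a(y)a(\pm y)\big|\leq c\,\alpha^2(|d|+|d'|).
\]
So both replacements cost at most $c\alpha^2M^7$. What remains is
\[
|a|_2^2\,\ip XX\ip RR+\sum_ya(y)a(-y)\,|\ip XR|^2\leq c\,\alpha^2\ell\,\norm R^2 .
\]
The estimate for $T^*$ is identical.
\end{proof}

\section{Conductivity lower bounds}\label{sec:lower}

We begin with some standard properties of the Duhamel product, cf.\ \cite{DLS78}. Let $E_a$ be the eigenvalues of $H$, write $A_{ab}$ for matrix elements in the eigenbasis, and set $\Omega_{ab}:=E_a-E_b$. Then
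\begin{equation}\label{eq:duhamel}
(A,B)_N=\sum_{a,b}\overline{A_{ab}}B_{ab}\,\Lambda_{ab},\qquad
\Lambda_{ab}:=\frac1{\Tr e^{-\beta H}}\int_0^1e^{-\beta(sE_a+(1-s)E_b)}\,ds .
\end{equation}
Convexity of the exponential gives
\begin{equation}\label{eq:dom}
(A,A)_N\leq\tfrac12\av{A^*A+AA^*}_N ,
\end{equation}
so these sums converge absolutely for admissible operators. Since $\beta\Omega_{ab}\Lambda_{ab}=(e^{-\beta E_b}-e^{-\beta E_a})/\Tr e^{-\beta H}$, we also have Kubo's identity
\begin{equation}\label{eq:kubo}
\big(i[H,A],B\big)_N=-\beta^{-1}\av{i[A,B]}_N
\end{equation}
for admissible $A$ and $B$ with $A$ symmetric. For $F\in\cA$ define
\[
\cD F:=i\sum_{x\in\Z}x\,[H_x,F]\in\cA,\qquad \cJ(F):=\av{\cD F}.
\]

\begin{proposition}\label{prop:var}
For all $F\in\cA$ and $\lambda>0$ we have $|\cJ(F)|\leq c\norm F$ and
\begin{equation}\label{eq:var}
|\cJ(F)|^2\leq\kappa(\lambda)\,\big(\lambda\norm F^2+\lambda^{-1}\norm{LF}^2\big).
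\end{equation}
\end{proposition}

\begin{proof}
Let $G:=F^{[N]}-\av{F^{[N]}}_N$. By \eqref{eq:J}, $(J,1)_N=\av J_N=0$. For $y$ away from the ends, \eqref{eq:J}, \eqref{eq:kubo} and $\av{[H,F_y]}_N=0$ give
\[
(J,F_y)_N=-\beta^{-1}\av{i[\cX-yH,F_y]}_N=-\beta^{-1}\av{(\cD F)_y}_N .
\]
Hence $N^{-1}\beta\,(J,G)_N\to-\cJ(F)$. For large $N$ we have $i[H,G]=(LF)^{[N]}$, which is centred. So \eqref{eq:dom} and \eqref{eq:limit} yield
\[
(G,G)_N\leq N\norm F^2+o(N),\qquad \big(i[H,G],i[H,G]\big)_N\leq N\norm{LF}^2+o(N).
\]
Moreover $(J,J)_N\leq\av{J^2}_N\leq cN$ by \eqref{eq:cluster}, and the first claim follows from the Cauchy--Schwarz inequality. Next, by \eqref{eq:duhamel},
\begin{equation}\label{eq:spectral}
\kappa_N(\lambda)=\frac{\beta^2}N\sum_{a,b}|J_{ab}|^2\Lambda_{ab}\,\frac{\lambda}{\lambda^2+\Omega_{ab}^2}.
\end{equation}
Another application of the Cauchy--Schwarz inequality gives
\[
\beta^2|(J,G)_N|^2\leq N\kappa_N(\lambda)\sum_{a,b}|G_{ab}|^2\Lambda_{ab}\big(\lambda+\lambda^{-1}\Omega_{ab}^2\big).
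\]
The last sum equals $\lambda(G,G)_N+\lambda^{-1}(i[H,G],i[H,G])_N$. Dividing by $N^2$ and letting $N\to\infty$ proves \eqref{eq:var}.
\end{proof}

From now on the dynamics enters only through the three balance laws
\begin{equation}\label{eq:balance}
Lr_x=p_{x+1}-p_x,\qquad Lp_x=\tau_x-\tau_{x-1},\qquad LS_x=r_x\wedge\tau_x+m_x-m_{x-1}.
\end{equation}
The first two are immediate. For the third, $S_x$ commutes with the kinetic energy, so that $LS_x=-\xi_x\wedge\nabla_{\xi_x}U_x-m_{x-1}$. Differentiating the invariance of $U$ under rotations of the first two axes gives $\xi_x\wedge\nabla_{\xi_x}U_x+r_x\wedge\tau_x+m_x=0$, and the claim follows.

\begin{lemma}\label{lem:static}
Let $\Theta:=\ip{p_0^\perp}{p_0^\perp}$ and $\Xi:=\ip{r_0^\perp}{r_0^\perp}$. Then $\ip{r_0^\perp}{\tau_0^\perp}=\Theta\geq\beta^{-1}$ and $\Xi>0$.
\end{lemma}

\begin{proof}
By \eqref{eq:balance}, the identity $\av{L(r_x^\perp p_0^\perp)}=0$ says that $\av{p_x^\perp p_0^\perp}-\av{r_x^\perp\tau_0^\perp}$ takes the same value at $x$ and at $x+1$. It tends to zero as $x\to\infty$, so it vanishes identically. Summing over $x$ gives $\ip{r_0^\perp}{\tau_0^\perp}=\Theta$. Next, $p_x^\perp=i[H,q_x^\perp]$, so $(p_x^\perp,p_y^\perp)_N=\beta^{-1}\delta_{xy}$ by \eqref{eq:kubo}. Now \eqref{eq:dom} and \eqref{eq:limit} show that $\Theta\geq\beta^{-1}$. Finally, $\Xi>0$ by the Cauchy--Schwarz inequality.
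\end{proof}

We now define the leading part of the test operator. Fix a smooth even function $\phi:\R\to[0,1]$ supported in $[-1,1]$ with $\phi(0)=1$. For $\ell\geq2$ set
\[
w(x):=\phi\big((x+\tfrac12)/\ell\big),\qquad k(x):=w(x)-w(x-1),\qquad k'(x):=k(x-1)-k(x).
\]
Since $w(-x)=w(x-1)$, the kernel $k$ is odd. Both $k$ and $k'$ sum to zero. They satisfy the hypotheses of Lemma~\ref{lem:slow} with $\alpha=c\ell^{-1}$ and $\alpha=c\ell^{-2}$, respectively. Let
\[
F^\ell:=\sum_xw(x)\,r_x^\perp p_0^\perp,\qquad \psi:=\sum_xk(x)\,r_x^\perp ,
\]
and note that
\begin{equation}\label{eq:psi}
L\psi=\sum_xk'(x)\,p_x^\perp,\qquad \psi_1-\psi=\sum_xk'(x)\,r_x^\perp .
\end{equation}

\begin{lemma}\label{lem:F}
We have $\norm{F^\ell}^2\leq c\ell$, and $\cJ(F^\ell)\to\Theta$ as $\ell\to\infty$. Moreover, for every $\sigma\in\R$ and $\chi\in\cA$,
\begin{equation}\label{eq:LF}
L(F^\ell-\psi\chi)\simeq\psi\,\big(\tau_0^\perp-\sigma r_0^\perp-L\chi\big)-(L\psi)\,\chi .
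\end{equation}
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{lem:wick}(i). The map $\cD$ is a derivation with $\cD p_0^\perp=\tau_{-1}^\perp$ and $\cD r_x^\perp=(x+1)p_{x+1}^\perp-xp_x^\perp$. Therefore
\[
\cJ(F^\ell)=\sum_xw(x)\av{r_x^\perp\tau_{-1}^\perp}-\sum_xx\,k(x)\av{p_x^\perp p_0^\perp}.
\]
By \eqref{eq:cum} and dominated convergence this tends to $\ip{r_0^\perp}{\tau_0^\perp}=\Theta$. Finally, \eqref{eq:balance} and summation by parts give
\[
LF^\ell\simeq-\sum_xk(x)\,p_x^\perp p_0^\perp+\psi\,\tau_0^\perp .
\]
As $k$ is odd and $p_x^\perp p_0^\perp\simeq p_{-x}^\perp p_0^\perp$, the first sum is equivalent to zero. For the same reason $\psi r_0^\perp\simeq0$. Now \eqref{eq:LF} follows from the Leibniz rule.
\end{proof}

In view of \eqref{eq:LF}, we look for $\chi$ such that $L\chi$ is close to $\tau_0^\perp-\sigma r_0^\perp$. Under tension, a truncated angular momentum will do. For an integer $M\geq2$ let
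\[
g(z):=(1-z/M)\,\mathbf 1_{\{0\leq z\leq M\}},\qquad \theta(z):=M^{-1}\mathbf 1_{\{1\leq z\leq M\}},
\]
so that $g(z)-g(z-1)=\delta_{z0}-\theta(z)$. Define
\begin{gather*}
\chi^M:=S_0-\sum_zg(z)\,\tilde r_z\wedge p_0,\qquad
R^M:=\sum_z\theta(z)\big(p_z\wedge p_0-\tilde r_z\wedge\tilde\tau_0\big),\\
G^M:=\sum_zg(z-1)\,\tilde r_z\wedge\tilde\tau_0-m_0 .
\end{gather*}

\begin{proposition}\label{prop:tension}
For every $M\geq2$,
\begin{equation}\label{eq:corrector}
\bar r\,\tau_0^\perp-f\,r_0^\perp=L\chi^M+R^M+G^M-G^M_{-1}.
\end{equation}
Furthermore, $\bar r=f\,\Xi/\Theta$. In particular, $\bar r\neq0$ if $f\neq0$.
\end{proposition}

\begin{proof}
By \eqref{eq:balance} and $p_0\wedge p_0=0$,
\[
\sum_zg(z)\,(L\tilde r_z)\wedge p_0=\sum_z\theta(z)\,p_z\wedge p_0 .
\]
With $G:=G^M+m_0$ we have $G_{-1}=\sum_zg(z)\,\tilde r_z\wedge\tilde\tau_{-1}$, and hence
\[
\sum_zg(z)\,\tilde r_z\wedge Lp_0=\tilde r_0\wedge\tilde\tau_0-\sum_z\theta(z)\,\tilde r_z\wedge\tilde\tau_0+G-G_{-1}.
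\]
On the other hand, the third law in \eqref{eq:balance} reads
\[
LS_0=\bar r\,\tau_0^\perp-f\,r_0^\perp+\tilde r_0\wedge\tilde\tau_0+m_0-m_{-1}.
\]
Subtracting the first two displays from the third gives \eqref{eq:corrector}.

Now pair \eqref{eq:corrector} with $r_0^\perp$. We have $\ip{r_0^\perp}{L\chi^M}=-\ip{Lr_0^\perp}{\chi^M}=0$, because $Lr_0^\perp\simeq0$. Also $\norm{R^M}\leq cM^{-1/2}$ by Lemma~\ref{lem:wick}(i). Letting $M\to\infty$ and using Lemma~\ref{lem:static}, we find $\bar r\,\Theta=f\,\Xi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $2\leq M\leq\ell$ and $F:=F^\ell-\bar r^{-1}\psi\chi^M$. We apply \eqref{eq:LF} with $\sigma=f/\bar r$ and insert \eqref{eq:corrector}. Since $\psi G^M_{-1}\simeq\psi_1G^M$, this gives
\begin{equation}\label{eq:LFtension}
\bar r\,LF\simeq\psi R^M-(\psi_1-\psi)\,G^M-(L\psi)\,\chi^M .
\end{equation}
By \eqref{eq:psi}, the operator $\psi\chi^M$ and each term in \eqref{eq:LFtension} is a sum of a bounded number of expressions as in Lemma~\ref{lem:wick}(i) and (iii). There $a$ is $k$ or $k'$, and $b$ is $\theta$, $g$ or $g(\cdot-1)$. The norms of these kernels satisfy
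\begin{gather*}
|k|_2\leq c\ell^{-1/2},\quad |k|_\infty\leq c\ell^{-1},\quad |k'|_2\leq c\ell^{-3/2},\quad |k'|_\infty\leq c\ell^{-2},\\
|\theta|_2=M^{-1/2},\quad |\theta|_1=1,\quad |g|_2\leq M^{1/2},\quad |g|_1\leq M .
\end{gather*}
As $M\leq\ell$, we obtain
\begin{gather*}
\norm{\psi\chi^M}\leq c\,(M/\ell)^{1/2},\qquad \norm{\psi R^M}\leq c\,(\ell M)^{-1/2},\\
\norm{(\psi_1-\psi)G^M}+\norm{(L\psi)\chi^M}\leq c\,\ell^{-1}.
\end{gather*}
By Proposition~\ref{prop:var}, $|\cJ(F)-\cJ(F^\ell)|\leq c\,(M/\ell)^{1/2}$. We choose $M=\lfloor\varepsilon\ell\rfloor$, with $\varepsilon\in(0,1)$ fixed so small that this error is at most $\Theta/4$. Together with Lemma~\ref{lem:F} this gives, for all large $\ell$,
\[
|\cJ(F)|\geq\Theta/2,\qquad \norm F^2\leq c\,\ell,\qquad \norm{LF}^2\leq c\,\ell^{-2}.
\]
Hence $\kappa(\lambda)\geq c\,(\lambda\ell+\lambda^{-1}\ell^{-2})^{-1}$ by \eqref{eq:var}, and the choice $\ell=\lambda^{-2/3}$ finishes the proof.
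\end{proof}

If $f=0$, then $\bar r=0$ and the left hand side of \eqref{eq:corrector} vanishes. The following cubic construction replaces it.

\begin{proposition}\label{prop:free}
Let $f=0$. For every sufficiently large $M$ there exist $\sigma\in\R$ and $\chi\in\cA$ such that $\chi$ and $R:=\tau_0^\perp-\sigma r_0^\perp-L\chi$ are centred and $M$-local, and
\[
\norm R^2\leq\frac c{\log M}.
\]
\end{proposition}

\begin{proof}
Note that $\tilde r=r$ and $\tilde\tau=\tau$. Let
\[
\eta(x,z):=\Big(1-\frac{\log(1+|x|+|z|)}{\log M}\Big)_+ ,
\]
and define
\[
\chi':=\sum_{x\in\Z}\sum_{z\geq0}\eta(x,z)\,r_x^\pa\,(r_z\wedge p_0)-\sum_{x\in\Z}\eta(x,0)\,r_x^\pa S_0 .
\]

\medskip
\emph{Step 1.} We compute $L\chi'$. Write $K(x,z):=\eta(x,z)\mathbf 1_{\{z\geq0\}}$. By \eqref{eq:balance} and summation by parts, the image of the double sum under $L$ is equivalent to
\begin{align*}
\sum_{x,z}\Big\{&\big(K(x-1,z)-K(x,z)\big)\,p_x^\pa\,(r_z\wedge p_0)
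+\big(K(x,z-1)-K(x,z)\big)\,r_x^\pa\,(p_z\wedge p_0)\\
&+\big(K(x,z)-K(x-1,z-1)\big)\,r_x^\pa\,(r_z\wedge\tau_0)\Big\}.
\end{align*}
The jump of $K$ at $z=0$ affects the last two terms. In the second it multiplies $p_0\wedge p_0=0$. In the third it produces
\[
\sum_x\eta(x,0)\,r_x^\pa\,(r_0\wedge\tau_0)=\sum_x\eta(x,0)\,r_x^\pa\,(LS_0-m_0+m_{-1}),
\]
and here the term with $LS_0$ is cancelled by the second sum in $\chi'$. We arrive at
\begin{equation}\label{eq:Lchi}
\begin{aligned}
L\chi'\simeq{}&\sum_{x,\,z\geq0}K_1(x,z)\,p_x^\pa\,(r_z\wedge p_0)+\sum_{x,\,z\geq1}K_2(x,z)\,r_x^\pa\,(p_z\wedge p_0)\\
&+\sum_{x,\,z\geq1}K_3(x,z)\,r_x^\pa\,(r_z\wedge\tau_0)+\sum_xK_1(x,0)\big(r_x^\pa m_0-p_x^\pa S_0\big),
\end{aligned}
\end{equation}
where
\begin{gather*}
K_1(x,z):=\eta(x-1,z)-\eta(x,z),\qquad K_2(x,z):=\eta(x,z-1)-\eta(x,z),\\
K_3(x,z):=\eta(x,z)-\eta(x-1,z-1).
\end{gather*}
These kernels are supported in $|x|+|z|\leq M+1$ and bounded by $c\,(1+|x|+|z|)^{-1}/\log M$. Hence
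\begin{equation}\label{eq:capacity}
|K_i|_2^2\leq c/\log M,\qquad i=1,2,3.
\end{equation}

\medskip
\emph{Step 2.} We apply Lemma~\ref{lem:wick}(i) and (ii) to \eqref{eq:Lchi}. Every cubic monomial there has two factors of type $\pa$ and one of type $\perp$. By reflection symmetry, factors of different types are uncorrelated. So only the two factors of type $\pa$ can be contracted, and \eqref{eq:capacity} yields
\begin{equation}\label{eq:linear}
\big\lVert L\chi'-\alpha_1\tau_0^\perp-\alpha_2r_0^\perp-\alpha_3p_0^\perp\big\rVert^2\leq c/\log M .
\end{equation}
The coefficient $\alpha_2$ is a real linear combination of correlations $\av{p^\pa_xp^\pa_0}$ and $\av{r^\pa_x\tau^\pa_0}$, and $|\alpha_2|\leq cM$ by \eqref{eq:cum}. The coefficient $\alpha_3$ is a real linear combination of correlations between $r^\pa$ and $p^\pa$. By the reality statement in Proposition~\ref{prop:cluster}(i), $\alpha_2$ is real and $\alpha_3$ is purely imaginary. Finally, the sum defining $\alpha_1$ telescopes along the diagonals $x-z=d$:
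\[
\alpha_1=\sum_{x,\,z\geq1}K_3(x,z)\av{r_x^\pa r_z^\pa}=-\sum_{d\in\Z}\eta(d,0)\av{r_d^\pa r_0^\pa}.
\]
As $M\to\infty$ this converges to $-\ip{r_0^\pa}{r_0^\pa}$, which equals $-\Xi$ by rotation invariance. By Lemma~\ref{lem:static}, $|\alpha_1|\geq\Xi/2>0$ for large $M$.

\medskip
\emph{Step 3.} Set $\chi:=(\chi'+\chi'^*)/(2\alpha_1)$ and $\sigma:=-\alpha_2/\alpha_1$. Taking the symmetric part of the operator in \eqref{eq:linear} removes the term $\alpha_3p_0^\perp$ and does not increase the seminorm. This gives the bound on $\norm R$. Both $\chi$ and $R$ are $M$-local, by their definitions and \eqref{eq:balance}. They are odd under reflection of the second axis, and therefore centred.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $\ell$ be large and $M:=\lceil\ell^{1/16}\rceil$, so that $M^8\leq c\,\ell^{1/2}$. With $\chi$ and $R$ as in Proposition~\ref{prop:free}, let $F:=F^\ell-\psi\chi$. By \eqref{eq:LF}, $LF\simeq\psi R-(L\psi)\chi$. Lemma~\ref{lem:slow} and \eqref{eq:psi} give
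\[
\norm{\psi\chi}^2\leq c\,\ell^{-1/2},\qquad
\norm{\psi R}^2\leq\frac c{\ell\log\ell}+c\,\ell^{-3/2},\qquad
\norm{(L\psi)\chi}^2\leq c\,\ell^{-5/2}.
\]
Thus, by Proposition~\ref{prop:var} and Lemma~\ref{lem:F}, for all large $\ell$,
\[
|\cJ(F)|\geq\Theta/2,\qquad \norm F^2\leq c\,\ell,\qquad \norm{LF}^2\leq\frac c{\ell\log\ell}.
\]
Now \eqref{eq:var} yields $\kappa(\lambda)\geq c\,\big(\lambda\ell+(\lambda\ell\log\ell)^{-1}\big)^{-1}$. Choosing $\ell=\lambda^{-1}(\log(1/\lambda))^{-1/2}$ proves the claim.
\end{proof}

\section{Heat transfer estimates}\label{sec:heat}

It remains to pass from the Laplace transform to the time domain.

\begin{proof}[Proof of Theorem~\ref{thm:heat}]
By \eqref{eq:J}, $Q(s)=\cX(s)-\cX$ and $J_{ab}=i\Omega_{ab}\cX_{ab}$. Hence
\[
D(s):=\frac1N\big(Q(s),Q(s)\big)_N=\frac1N\sum_{a,b}|\cX_{ab}|^2\Lambda_{ab}\,\big|e^{is\Omega_{ab}}-1\big|^2 .
\]
By Minkowski's inequality $\sqrt D$ is subadditive. Writing $D^*(t):=\max_{s\leq t}D(s)$, we deduce that $D(s)\leq(1+s/t)^2D^*(t)$ for all $s\geq0$. Moreover,
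\[
\frac{\lambda^2}2\int_0^\infty e^{-\lambda s}\big|e^{is\Omega}-1\big|^2\,ds=\frac{\lambda\,\Omega^2}{\lambda^2+\Omega^2},\qquad \Omega\in\R .
\]
Comparing with \eqref{eq:spectral} at $\lambda=1/t$, we get
\[
\kappa_N(1/t)=\frac{\beta^2}{2t^2}\int_0^\infty e^{-s/t}D(s)\,ds\leq\frac{5\beta^2}{2t}\,D^*(t).
\]
Finally, $D(s)\leq N^{-1}\av{Q(s)^2}_N$ by \eqref{eq:dom}. Letting $N\to\infty$ and applying Theorem~\ref{thm:main} gives the result with $c_2=2c_1/(5\beta^2)$.
\end{proof}

\end{document}
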